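\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
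\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\bB}{\mathbf B}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title[One alteration for all exponents]{Test ideals in mixed characteristic:\\ one alteration for all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal integral scheme of finite type over an excellent local ring with a dualizing complex, let $K_X+\Delta$ be $\bQ$-Cartier, and let $\fa$ be a nonzero ideal sheaf. We show that one alteration computes the test ideals $\tau(\cO_X,\Delta,\fa^t)$ for all real $t\geq0$ at once, with no perturbation. In particular, the jumping numbers are rational with bounded denominators. The statement fails for two independent exponents, and it fails over a general excellent base.
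\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a normal integral excellent scheme with a dualizing complex, $\Delta$ a $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier, and $\fa$ a nonzero ideal sheaf. For a normal alteration $\pi:Y\to X$ with $\fa\cO_Y=\cO_Y(-M)$ and a real number $t\geq0$, put
\[
\tau_Y(t):=\Tr\big(\pi_*\cO_Y(\lceil K_Y-\pi^*(K_X+\Delta)-tM\rceil)\big),
\qquad
\tau(\cO_X,\Delta,\fa^t):=\bigcap_Y\tau_Y(t).
\]
The sheaves $\tau_Y(t)$ shrink as $Y$ grows. In characteristic zero the intersection is the multiplier ideal, and a log resolution attains it for every $t$. For $F$-finite schemes of characteristic $p$ it is the test ideal \cite{BST}, and again one alteration attains it for every $t$, by Schwede--Tucker--Zhang \cite{STZ} and Schwede--Tucker \cite{ST}. Their results are tied to the discreteness and rationality of $F$-jumping numbers; see also \cite{BMS,KLZ}.

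In mixed characteristic, Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite[Theorems A and B]{BMP24} proved stabilization when $X$ is of finite type over a DVR. They fix a rational exponent $t$ and add a small perturbation $\epsilon G$ to $\Delta$, and their alteration depends on both $t$ and $\epsilon$. Stability under perturbation is recorded as unknown in \cite[Section 3]{OPTWX}. The first jumping number, called the plus-pure threshold, has been computed or bounded for special hypersurfaces \cite{CPQST,Yam}.

\subsection{The motivating question}
Stabilization for each fixed $t$ does not control how the ideals vary with $t$. To get such control, one needs an alteration that behaves like a log resolution.

\begin{question*}
In mixed characteristic, is there one alteration $Y\to X$ such that $\tau(\cO_X,\Delta,\fa^t)=\tau_Y(t)$ for all $t\geq0$?
\end{question*}

\subsection{The main results}
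The answer is positive over an excellent local base of any dimension, with any residue field.

\begin{theoremA}[Section \ref{sec:ideals}]
Let $X$ be a normal integral scheme of finite type over an excellent local ring with a dualizing complex, and let $\Delta$ and $\fa$ be as above. Then there is a normal alteration $Y\to X$ such that
\[
\tau(\cO_X,\Delta,\fa^t)=\tau_Y(t)\qquad\text{for all real }t\geq0,
\]
and the same holds for every larger alteration. Moreover:
\begin{enumerate}
\item[(a)] There is an integer $n\geq1$ such that $\tau(\cO_X,\Delta,\fa^t)$ depends only on $\lfloor nt\rfloor$.
\item[(b)] For each $t$ and each effective Cartier divisor $G$, the ideal is unchanged when $\Delta$ is replaced by $\Delta+\epsilon G$ with $0<\epsilon\ll1$.
\item[(c)] Its formation commutes with regular morphisms between such schemes, in particular with localization and completion.
\end{enumerate}
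\end{theoremA}

By (b), these ideals are those of \cite{BMP24} when the base is a DVR. The case $\fa=(p)$ gives \cite[Theorem A]{BMP24} with one alteration for all $\epsilon\geq0$. The case of a fixed exponent, which we prove on the way, contains \cite[Conjectures 10.1 and 10.3]{BMP24}.

Theorem A is sharp in two directions. It fails for two exponents, already on $\Spec\bZ_p[[x]]$ (Example \ref{ex:two}). It also fails for the affine plane over a suitable excellent Dedekind domain (Example \ref{ex:base}).

The main input is the following local statement.

\begin{theoremB}[Section \ref{sec:local}]
Let $(R,\m)$ be a complete Noetherian local domain of dimension $d$ and residue characteristic $p>0$, and let $0\neq f\in\m$. There is an integer $n\geq1$ such that, for every $\eta\in H^d_\m(R)$, the set
\[
\{t\in\bQ_{\geq0}\mid f^t\eta=0\text{ in }H^d_\m(R^+)\}
\]
has a least element, and this element lies in $\frac1n\bZ$.
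\end{theoremB}

\subsection{Other applications}
By Theorem A(a), the plus-pure threshold and all higher jumping numbers of any ideal are rational and have no accumulation point. This holds on singular schemes too. We also obtain the stabilization of adjoint ideals predicted in \cite[Conjecture 10.4]{BMP24}; see Corollary \ref{cor:adjoint}.

\subsection{Idea of the proof}
In characteristic $p$, Frobenius multiplies jumping numbers by $p$. Katzman, Lyubeznik and Zhang \cite{KLZ} combine this with the Hartshorne--Speiser--Lyubeznik theorem to prove discreteness. We follow their plan. In mixed characteristic, Frobenius is defined on the classes in $H^d_\m(R^+)$ killed by $p^{1/p}$. We must show that it can be iterated on the relevant classes, and that all the iterates come from one finite extension of $R$.

Both points follow from the cohomology of the infinite root stack over a log resolution of $R[1/p]$. This cohomology plays the role of the Riemann--Hilbert complex $\mathrm{RH}(j_*\bZ_p)$ in \cite[Theorem C]{BMP24}. We twist it by $f^{-t}$. As long as $t$ does not cross a fraction of small denominator, the twist changes it only by small $p$-torsion. So a class that dies between two such fractions is killed by a small power of $p$. Combined with the almost purity theorem, the same computation gives the required finiteness.

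Sections \ref{sec:frob}--\ref{sec:local} prove Theorem B. Section \ref{sec:pairs} globalizes it, and Section \ref{sec:ideals} reduces arbitrary ideals to principal ones.

\section{Preliminaries}

\subsection{Trace images}
Alterations and finite covers are normal and are taken inside a fixed algebraic closure of the function field. We omit pullbacks of divisors from the notation. For $X$ normal, integral and excellent with a dualizing complex, an alteration $\pi:Y\to X$, and $x\in X$, put
\[
\tau_Y:=\Tr(\pi_*\omega_Y)\subseteq\omega_X,\qquad
\widehat\tau_x:=\bigcap_Y\tau_Y\widehat{\cO}_{X,x}.
\]
If $x$ has residue characteristic zero, any $Y$ with rational singularities over $x$ attains this intersection; compare \cite[Theorem 8.1]{BST}. Log resolutions of excellent $\bQ$-schemes exist by Hironaka and Temkin \cite{Tem}. We also use Popescu's theorem \cite{Pop}: a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones.

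\begin{lemma}[{\cite[Lemma 8.34]{BMP24}}]\label{lem:stab}
On a Noetherian scheme, let $\{\mathcal G_\lambda\}$ be a downward directed family of coherent subsheaves of a coherent sheaf, all containing a coherent subsheaf $\mathcal G$. If $\widehat{\mathcal G}_x=\bigcap_\lambda\widehat{\mathcal G}_{\lambda,x}$ for all points $x$, then $\mathcal G=\mathcal G_\lambda$ for some $\lambda$.
\end{lemma}

\subsection{Vanishing and $+$-stable sections}
Let $(R,\m)$ be an excellent local domain of residue characteristic $p>0$. Let $Y$ be a normal integral proper $R$-scheme, and let $F$ be a $\bQ$-divisor on $Y$. When $R$ is complete, put
\[
\bB^0(Y,F):=\bigcap_{Y'\to Y\text{ finite}}\Tr H^0\big(Y',\cO_{Y'}(\lceil K_{Y'}-F\rceil)\big).
\]

\begin{theorem}[{\cite{Bha}, \cite[Section 3, Lemma 4.8, Corollary 4.13, Proposition 4.29]{BMP23}}]\label{thm:bhatt}\
\begin{enumerate}
\item[(a)] If $-F$ is $\bQ$-Cartier, big and semiample, then $H^i_\m(Y^+,\cO(F))=0$ for $i<\dim Y$.
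\end{enumerate}
Assume now that $R$ is complete.
\begin{enumerate}
\item[(b)] The $\m$-adic completion of $R^+$ is a perfectoid big Cohen--Macaulay (BCM) algebra. If $R$ is regular, then $R^+/p^j$ is faithfully flat over $R/p^j$ for all $j$.
\item[(c)] If $p\neq0$ in $R$ and $Y\to\Spec R$ is birational, then $\RG(Y^+,\cO/p)=R^+/p$.
\item[(d)] The module $\bB^0(Y,F)$ is the image of the inverse limit of the groups $H^0$ defining it. If $F$ is $\bQ$-Cartier, one may use alterations in place of finite covers. If $(Y,F)$ is defined over an excellent local ring with completion $R$, one may use only the covers defined over that ring.
\end{enumerate}
\end{theorem}

Thus, if $x$ has residue characteristic $p$ and $R=\widehat{\cO}_{X,x}$ has dimension $d$, then $\widehat\tau_x$ is the Matlis dual of the image of $H^d_\m(R)\to H^d_\m(R^+)$. The next lemma is a form of \cite[Theorem 7.2]{BMP23}, with the same proof.

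\begin{lemma}\label{lem:lift}
Assume that $R$ is complete and that $-F$ is $\bQ$-Cartier, big and semiample. Let $E\not\subseteq\operatorname{Supp}F$ be a prime divisor with normalization $E^\nu$. Then every element of $\bB^0(E^\nu,F)$ is the residue of an element of $\bB^0(Y,F-E)$.
\end{lemma}

\begin{proof}
Choose compatible prime divisors $E'$ over $E$ on the finite covers $Y'$. Their limit is $E^+\subseteq Y^+$; let $\mathcal I$ be its ideal and $r=\dim Y$. By Theorem \ref{thm:bhatt}(a), the map $H^{r-1}_\m(E^+,\cO(F))\to H^r_\m(Y^+,\mathcal I(F))$ is injective. Dually,
\[
\varprojlim H^0(Y',\omega_{Y'}(E'-F))\longrightarrow\varprojlim H^0(E',\omega_{E'}(-F))
\]
is surjective. Residues commute with traces, and $E'$ is at most the pullback of $E$. Now apply Theorem \ref{thm:bhatt}(d).
\end{proof}

\subsection{Almost zero classes}
Let $(R,\m)$ be a complete local domain of dimension $d$ and residue characteristic $p$. A class in $H^d_\m(R^+)$ is \emph{$g$-almost zero} if $g^\epsilon$ kills it for all rational $\epsilon>0$. It is \emph{almost zero} if this holds for some $0\neq g\in R$.

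\begin{theorem}[{\cite[Lemma 4.5, Proposition 5.7]{MS}, \cite{CLMST}, \cite[Claim 7.11]{BMP24}}]\label{thm:bcm}
A class in $H^d_\m(R)$ dies in some perfectoid BCM $R$-algebra if and only if it becomes almost zero in $H^d_\m(R^+)$. One $\m$-adically complete perfectoid BCM $R^+$-algebra kills all such classes.
\end{theorem}

In characteristic $p$ these classes form the tight closure of zero \cite{Hoc}, and they die in $R^+$ by Smith's theorem \cite{Smi}.

\section{Frobenius-stable submodules of local cohomology}\label{sec:frob}

\subsection{The statement}

\begin{setting}\label{set:main}
Let $k$ be algebraically closed of characteristic $p$, let $W=W(k)$, and let $A=W[[x_2,\dots,x_d]]$ with $d\geq2$ and maximal ideal $\m$. Let $R\subseteq A^+$ be a finite normal extension of $A$, and let $f\in R$ be a nonzero nonunit. Fix $0\neq g\in pA\cap fR$ such that $R[1/g]$ is \'etale over $A$. Put $B=\prod_\sigma A^+$, where $\sigma$ runs over the $A$-embeddings $R\to A^+$. It is an $R$-algebra through the maps $\sigma$, and an $A^+$-algebra diagonally.
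\end{setting}

For $t\in\bQ$ put $H(t)=H^d_\m(f^{-t}B)$. There are transition maps $H(t)\to H(t')$ for $t\leq t'$, and multiplication by $f$ identifies $H(t+1)$ with $H(t)$. For $0\neq a\in W[\zeta_{p^\infty}]$, Theorem \ref{thm:bhatt}(a) identifies the $a$-torsion $H(t)[a]$ with $H^{d-1}_\m(f^{-t}B/a)$.

Let $\rho=(\zeta_{p^2}-1)^{p-1}$, so that $\rho^p$ is a unit times $p$. The $p$-th power map $f^{-t}B/\rho\to f^{-pt}B/\rho^p$ is bijective. It induces a $p$-linear bijection
\[
\varphi:H(t)[\rho]\longrightarrow H(pt)[p]
\]
that commutes with the transition maps. Given $n\geq1$ and $t\in\frac1n\bZ$, we call $\eta\in H(t)$ \emph{short} if its image in $H(t')$ is $g$-almost zero for some $t'\in[t,t+\frac1n)$.

\begin{proposition}\label{prop:main}
There are an integer $n\geq1$ and $A$-submodules $Z(t)\subseteq H(t)[p]$, for $t\in\frac1n\bZ$, with the following properties.
\begin{enumerate}
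\item[(a)] They are compatible with the transition maps, and $fZ(t+1)=Z(t)$.
\item[(b)] Each $Z(t)$ lies in the image of $H^d_\m(f^{-t}\prod_\sigma S)$ for some finite extension $S\subseteq A^+$ of $A$. In particular, it is Artinian.
\item[(c)] For $t\geq0$, every short class in the image of $H^d_\m(R)\to H(t)$ lies in $Z(t)$.
\item[(d)] If $\eta\in Z(t)$ is short, then $\rho\eta=0$ and $\varphi(\eta)\in Z(pt)$.
\end{enumerate}
\end{proposition}

The proof occupies this section. Fix $l_0\geq2$, to be chosen large at the end, and put
\[
\varpi=\zeta_{p^{l_0}}-1,\qquad O=W[\varpi],\qquad O_\infty=W[\zeta_{p^\infty}].
\]
An exponent is \emph{bounded} if it depends only on $d$. The letter $a$ denotes a nonzero element of $O$.

\subsection{The root stack}
Choose a projective birational map $Y\to\Spec R$ that is an isomorphism over $R[1/g]$, such that $Y[1/p]$ is regular and $\Div g$ has simple normal crossing support $\bigcup E_j$ on it. Let $\cY$ be the adic generic fibre of the $p$-adic completion of $Y$. We work in the $v$-topology \cite{Sch17}. Let $\cS\to\cY_O$ be the stack of compatible systems of roots, of all orders, of the line bundles $\cO(E_j)$ with their canonical sections. On an open set $\cV$ where the $E_j$ have equations $T_1,\dots,T_r$, it is $[\cV[T_1^{1/\infty},\dots,T_r^{1/\infty}]/\widehat\bZ(1)^r]$.

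For $m\geq1$, the line bundles $\cO(\frac1m\Div f)$ and $\cO(\frac1m\Div g)$ exist on $\cS$, and $f$ and $g$ trivialize their $m$-th powers. Let $\cS_m\to\cS$ be the $\mu_m^2$-torsor of $m$-th roots of these trivializations. On $\cS_m$ the canonical sections become functions $v$ and $h$, with $v^m=f$ and $h^m=g$.

For $t,\delta\in\frac1m\bZ$, the free $\cO^+$-module on the symbol $v^{-mt}h^{-m\delta}$ descends to an invertible $\cO^+$-module $f^{-t}g^{-\delta}\cO^+$ on $\cS$, independent of $m$. Put
\[
\cO_a=\cO^{\circ\circ}/a\cO^{\circ\circ},\qquad
K_a(t,\delta)=\RG(\cS,f^{-t}g^{-\delta}\cO^+\otimes_{\cO^+}\cO_a),\qquad K_a(t)=K_a(t,0).
\]
There are transition maps as $t$ and $\delta$ increase. We use the topologically nilpotent functions $\cO^{\circ\circ}$ because they have no higher cohomology on affinoid perfectoids. This follows from the almost vanishing for $\cO^+$ \cite[Proposition 8.8]{Sch17}.

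Each $\sigma$ gives an absolute integral closure of $Y$ over $A^+$. Let $\cY^+$ be the disjoint union of their generic fibres. It is perfectoid. It maps to $\cS$, because every $\frac1mE_j$ is Cartier on $Y^+[1/p]$. Theorem \ref{thm:bhatt}(c) gives $\RG(\cY^+,\cO_a)=(p^{1/p^\infty})\otimes B/a$. So pullback to $\cY^+$ yields compatible maps
\begin{equation}\label{eq:toB}
K_a(t)\to f^{-t}B/a,\qquad H^{d-1}_\m(K_a(t))\to H(t)[a].
\end{equation}

\subsection{Small changes of the twist}

\begin{lemma}\label{lem:tube}
There is an integer $n\geq1$ with the following property. Let $t\in\frac1n\bZ$, let $t'\in[t,t+\frac1n)$ be rational, and let $\delta\geq0$ be small enough in terms of $t'$. Then, for every $a$, the cone of $K_a(t)\to K_a(t',\delta)$ has cohomology killed by $\varpi^2$ in degrees at most $d$.
\end{lemma}

\begin{proof}
\emph{Step 1: tubular neighbourhoods} (compare \cite{Kie}).
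Let $\Omega$ be the coherent sheaf of continuous differentials of $Y$ over $W$. On a chart $\Spec A[z]/I$, it is generated by the $dx_i$ and $dz_i$ modulo $dI$. The closed points of $Y[1/p]$ are finite over $W[1/p]$, so the fibres of $\Omega$ there are the cotangent spaces. Hence $\Omega[1/p]$ is locally free. Locally on $Y[1/p]$, we can therefore choose equations $T_j$ of the $E_j$ and $W$-derivations $\partial_i$ with $\partial_iT_j=\delta_{ij}$.

A $p$-power multiple of $\partial_1$ preserves a finite type $A$-model of such a chart. So $\partial_1$ extends to a bounded derivation of the corresponding affinoid algebra $D$. For $e\gg0$, Taylor expansion along $\partial_1$ gives an isomorphism $D\langle T_1/p^e\rangle\cong(D/T_1)\langle T_1/p^e\rangle$. Its inverse sends the class of $u$ to $\sum_i(-T_1)^i\partial_1^iu/i!$. Repeat this with the other $T_j$, and rescale them.

We find that $\cY$ has a basis of open sets $\cW\times\bD^r$, with $\cW$ affinoid, on which the $E_j$ are the coordinate hyperplanes. There $f$ and $g$ are monomials in $T$ times units $u_1$ and $u_2$. After shrinking the polydisc, $|u_i|\leq1$, and $u_i$ differs from its restriction to $T=0$ by a unit of $\cO^+$.

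\emph{Step 2: the local computation.}
Put $D=t\Div f$ and $D'=t'\Div f+\delta\Div g$ on $Y[1/p]$. Let $q$ be a power of $p$, and assume
\begin{equation}\label{eq:close}
0\leq t'-t\leq1/q,\qquad0\leq\delta\leq1/q,\qquad\lfloor qD\rfloor=\lfloor qD'\rfloor.
\end{equation}
For a quasi-compact open $\cV\subseteq\cY$, let $Q(\cV)$ be the cone in question, formed over $\cV_{O_\infty}$. We claim that $H^i(Q(\cV))$ is killed by $p^{c/q}$, for a constant $c$ depending only on $\cV$ and $i$.

First let $\cV=\cW\times\bD^r$. Work over an affinoid perfectoid $\Spa(P,P^+)\to\cW_{O_\infty}$ on which the $u_i|_{T=0}$ have all roots. The source of our map becomes
\[
\bigoplus_{\beta\in\bQ^r,\ \beta\geq-D}\RG\big(\widehat\bZ(1)^r,(P^{\circ\circ}/a)\,T^\beta\big),
\]
and the target is the same sum over $\beta\geq-D'$. On the common summands the map is multiplication by $u_1^{t'-t}u_2^\delta$. This divides $p^{c_0/q}$, for a constant $c_0\geq1$ depending only on $\cV$.

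For each other summand, \eqref{eq:close} gives an index $j$ with $q\beta_j\notin\bZ$. So some group element acts on it by a root of unity $\zeta$ with $\zeta^q\neq1$. Its cohomology is killed by $\zeta-1$, which divides $p^{1/q}$. The Leray spectral sequence over $\cW_{O_\infty}$ now proves the claim for $\cV$.

A general $\cV$ has a finite cover by such open sets. In the \v Cech spectral sequence for $H^i$, the intersections contribute only through degrees less than $i$. The claim follows by induction on $i$.

\emph{Step 3: conclusion.}
Choose $q$ so large that $\varpi$ kills $H^i(Q(\cY))$ for $i\leq d$. Since $\operatorname{Gal}(O_\infty/O)\cong\bZ_p$, the corresponding groups over $O$ are killed by $\varpi^2$. Let $n$ be $q$ times the product of the nonzero multiplicities of $f$ along the $E_j$. Then $\lfloor qs\Div f\rfloor$ jumps only at $s\in\frac1n\bZ$, so the data in the statement satisfy \eqref{eq:close}.
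\end{proof}

\subsection{The perfectoid tower}
Let $A_\infty$ be the $p$-adic completion of $A[\zeta_{p^\infty},(1+x_i)^{1/p^\infty}]\subseteq A^+$. It is perfectoid, and it is a completed union of finite regular extensions of $A$. Hence $A^+/a$ is faithfully flat over $A_\infty/a$. For $l\geq l_0$ put $\Gamma_l=p^l\bZ_p(1)^{d-1}\rtimes(1+p^l\bZ_p)$. On generic fibres, $A_\infty$ is a $\Gamma_{l_0}$-torsor over $A\otimes_WO$.

Let $\cS_{m,\infty}$ be the pullback of this torsor to $\cS_m$. It is a torsor over $\cS$ under $G_m=\mu_m^2\rtimes\Gamma_{l_0}$. With $C_{m,a}=\RG(\cS_{m,\infty},\cO_a)$, we get
\begin{equation}\label{eq:descent}
K_a(t,\delta)=\RG(G_m,\,C_{m,a}\cdot v^{-mt}h^{-m\delta})\qquad(t,\delta\in\tfrac1m\bZ).
\end{equation}
Increasing $\delta$ by $1/m$ corresponds to multiplication by $h$ on $C_{m,a}$.

Let $R_m=R[v,h]/(v^m-f,h^m-g)$. Let $P_m$ be the ring of sections of $\cO^+$ on the generic fibre of the perfectoidization $(R_m\otimes_AA_\infty)_{\rm perfd}$, and let $J$ be the kernel of $A_\infty\to(A_\infty/g)_{\rm perfd}$. We use the following facts from \cite[Theorem 7.4, Section 10]{BS}.
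\begin{itemize}
\item The ideal $J$ is idempotent modulo $a$, and it lies in $(p^{1/p^\infty})$.
\item For a perfectoid $A_\infty$-algebra $P$, the completion of $P/JP$ is $(P/g)_{\rm perfd}$, which is reduced. So $h\in JP_m+aP_m$, and $J$ generates the ideal $(g^{1/p^\infty})$ in $A^+/a$.
\item (Almost purity, \cite[Theorem 10.9]{BS}.) Multiplication by any element of $J$ on $P_m/a$ factors through a finite free $A_\infty/a$-module.
\end{itemize}

\begin{lemma}\label{lem:tower}\
\begin{enumerate}
\item[(a)] For $l\gg0$, multiplication by $h^2$ on $P_m/a$ factors $\Gamma_l$-equivariantly through some $(A_\infty/a)^e$.
\item[(b)] The cones of $P_m/a\leftarrow P_m^{\circ\circ}/a\to C_{m,a}$ have cohomology killed by $J$.
\item[(c)] The ideal $J$ kills $H^i_\m(C_{m,a})$ for $i<d-1$. It also kills the kernel of the map $H^{d-1}_\m(C_{m,a})\to H^{d-1}_\m(B/a)^{m^2}$ given by pullback to the trivial torsor $\cY^+\times_\cS\cS_m$.
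\end{enumerate}
\end{lemma}

\begin{proof}
(a) Factor multiplication by $h$ as $\beta\alpha$ through $(A_\infty/a)^e$. Choose $\Gamma_l$ fixing the images of the basis vectors under $\beta$ and under $\alpha\beta$. Then $\beta$ is equivariant, and $(\gamma\alpha\gamma^{-1})\beta=\alpha\beta$ for $\gamma\in\Gamma_l$. Composing with $\alpha$ shows that $\alpha h$ is equivariant. Finally, $h^2=\beta\circ(\alpha h)$.

(b) The claim for the first map is clear. For the second, let $P$ be any perfectoid $A_\infty$-algebra, and let $\cT\to\Spa(P[1/p],P)$ be a map of $v$-stacks that is an isomorphism where $g\neq0$. Push the sheaves $\cO_a$ forward to the underlying space of the target. The cone of the comparison map is supported on $\{g=0\}$, where $J$ kills the stalks of $\cO^+/a$. As $J$ is idempotent modulo $a$, it kills the cohomology of the cone of $P^{\circ\circ}/a\to\RG(\cT,\cO_a)$. Apply this to $P=P_m$ and $\cT=\cS_{m,\infty}$.

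(c) The sequence $x_2,\dots,x_d$ is regular on $A_\infty/a$, so the first claim follows from (b) and almost purity. For the second, let $P$ be the $p$-completion of $P_m\otimes_{A_\infty}\widehat{A^+}$. The map $P_m/a\to P/a$ is faithfully flat, hence injective on local cohomology. Now apply the argument of (b) to $P$ and $\cT=\cY^+\times_\cS\cS_m$.
\end{proof}

Call an $A$-linear map \emph{small} if its image is finitely generated. As in \cite[Section 5]{Sch13}, we use the following principle. It is clear in the quotient category by the finitely generated modules.
\begin{itemize}
\item[$(*)$] Suppose that $i+1$ composable maps of first quadrant spectral sequences are small on the $E_2$-terms of total degree $i$. Then their composite is small on the abutment in degree $i$.
\end{itemize}
The next lemma is a version of Tate's computation \cite{Tat}.

\begin{lemma}\label{lem:tate}
For $l\geq l_0$ and $i<d$, a bounded power of $\varpi$ is small on $H^i(\Gamma_l,A_\infty/p)$.
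\end{lemma}

\begin{proof}
We have $A_\infty/p=\bigoplus_\beta(A/p)\otimes_k(O_\infty/p)(1+x)^\beta$, with $\beta\in(\bZ[1/p]\cap[0,1))^{d-1}$. For all but finitely many $\beta$, an element of $p^l\bZ_p(1)^{d-1}$ acts on the summand by a root of unity $\zeta$ such that $\zeta-1$ divides $\varpi$. Then $\varpi^2$ kills its $\Gamma_l$-cohomology.

For the remaining summands, $(*)$ and Hochschild--Serre allow us to increase $l$ once. So we may assume that $p^l\bZ_p(1)^{d-1}$ acts trivially on them. By $(*)$ again, it suffices to show that $\varpi H^i(1+p^l\bZ_p,O_\infty/p)$ has finite dimension over $k$.

Let $\gamma=1+p^l$ and $O_j=W[\zeta_{p^j}]$. Then $O_\infty$ is the direct sum of $O_l$ and the $\gamma$-stable modules $\zeta_{p^j}^eO_{j-1}$, for $j>l$ and $0<e<p$. Put $u=\zeta_{p^{j-l}}^e-1$. For $y\in O_{j-1}$,
\[
(\gamma-1)(\zeta_{p^j}^ey)=\zeta_{p^j}^e\big(u\gamma(y)+(\gamma-1)y\big).
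\]
In the normalized valuation of $O_{j-1}$, the element $u$ has valuation $p^{l-1}$. The operator $\gamma-1$ raises valuations by at least $p^l-1>p^{l-1}$. So on this summand $\gamma-1$ is $u$ times an automorphism. When $j\geq l+l_0$, its cohomology modulo $p$ is therefore killed by $\varpi$.
\end{proof}

\subsection{Injectivity and finiteness}
Fix $n$ as in Lemma \ref{lem:tube}. Let $I_a(t)\subseteq H(t)[a]$ be the image of the second map in \eqref{eq:toB}.

\begin{lemma}\label{lem:key}
There is a bounded $b$ such that the following hold for all $t\in\frac1n\bZ$.
\begin{enumerate}
\item[(a)] If $\theta\in H^{d-1}_\m(K_a(t))$ has short image in $H(t)$, then $\varpi^b\theta=0$.
\item[(b)] The module $\varpi^bI_p(t)$ lies in the image of $H^d_\m(f^{-t}\prod_\sigma S)$, for a finite extension $S$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $t'$ as in the definition of short, and take $m$ large and divisible. By \eqref{eq:descent}, there is a spectral sequence with $E_2^{ij}=H^i(G_m,H^j_\m(C_{m,a})v^{-mt'}h^{-m\delta})$ converging to $H^{i+j}_\m(K_a(t',\delta))$. By Lemma \ref{lem:tower}(c), multiplication by $h$ kills the rows $j<d-1$. It also kills the image of $\theta$ in $E_2^{0,d-1}$.

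Hence $\theta$ dies in $H^{d-1}_\m(K_a(t',d/m))$. So it comes from $H^{d-2}_\m$ of the cone in Lemma \ref{lem:tube}. That cone lives in degrees at least $-1$, so $\varpi^{2d}\theta=0$.

(b) Let $i<d$, and let $m$ be a multiple of $n$. Take $l\gg0$, so that $\Gamma_l$ is open and normal in $G_m$. By Lemmas \ref{lem:tower}(a),(b) and \ref{lem:tate}, a bounded power of $\varpi h$ is small on $H^i(\Gamma_l,C_{m,p})$. Apply $(*)$ to the Hochschild--Serre spectral sequence for the finite group $G_m/\Gamma_l$. We get a bounded $e$ such that $\varpi^e$ times the map
\[
H^i(K_p(t))\longrightarrow H^i(K_p(t,e/m))
\]
is small. Since $e$ does not depend on $m$, we may take $m$ so large that Lemma \ref{lem:tube} applies. The kernel of this map is then killed by $\varpi^2$. So $\varpi^{e+2}H^i(K_p(t))$ is finitely generated.

Write $f^{-t}B/p$ as the colimit of the modules $B_S=(f^{-t}\prod_\sigma S)/p$. For a complex $K$ of $A\otimes_WO$-modules, consider the cone of
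\[
\varinjlim_S\mathbf R\!\Hom(K,B_S)\longrightarrow\mathbf R\!\Hom(K,f^{-t}B/p).
\]
It vanishes when $K$ is a finitely generated module. So for $K=\tau_{\leq d-1}K_p(t)$, its cohomology is killed by $\varpi^{d(e+2)}$. Thus $\varpi^{d(e+2)}$ times the map $K\to f^{-t}B/p$ factors through some $B_S$. Truncation does not change $H^{d-1}_\m$, so (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
As $b$ is bounded, we can choose $l_0$ so that $\varpi^{4b}$ divides $\rho$. Put $Z(t)=\varpi^{2b}I_p(t)$. Then (a) is clear, and (b) is Lemma \ref{lem:key}(b).

Let $I(t)=\bigcup_aI_a(t)$. We claim that
\begin{equation}\label{eq:torsion}
\varpi^b\cdot\big(I(t)[a]\big)\subseteq I_a(t).
\end{equation}
Suppose that the image of $\theta\in H^{d-1}_\m(K_{aa'}(t))$ in $H(t)$ is killed by $a$. Then the class it induces in $H^{d-1}_\m(K_{a'}(t))$ maps to zero in $H(t)$. By Lemma \ref{lem:key}(a), that class is killed by $\varpi^b$. The exact sequence $0\to\cO_a\to\cO_{aa'}\to\cO_{a'}\to0$ now gives \eqref{eq:torsion}.

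Multiplication by $\varpi$ maps $(R\otimes_WO)/a$ to $K_a(0)$, and $H^d_\m(R\otimes_WO)$ is $\varpi$-divisible. So its image lies in $I(t)$ for $t\geq0$. A class $\eta$ as in (c) is thus $\varpi^{3b}\eta'$ for some $\eta'\in I(t)$. Lemma \ref{lem:key}(a) gives $\varpi^b\eta=0$, so $p\eta'=0$. By \eqref{eq:torsion}, $\eta\in Z(t)$.

For (d), write $\eta=\varpi^{2b}\eta'$ with $\eta'\in I_p(t)$. Again $\varpi^b\eta=0$, so $\rho\eta'=0$, and $\varpi^b\eta'\in I_\rho(t)$ by \eqref{eq:torsion}. The $p$-th power map of sheaves on $\cS$ shows that $\varphi(I_\rho(t))\subseteq I_p(pt)$. Hence $\varphi(\eta)=\varpi^{pb}\varphi(\varpi^b\eta')\in Z(pt)$.
\end{proof}

\section{Arbitrary residue fields}

Let $V$ be a Cohen ring with residue field $k$, and let $A=V[[x_2,\dots,x_d]]$. Choose lifts of a $p$-basis of $k$, and embed $V$ in $W(\overline k)$ so that they become Teichm\"uller elements. Put $A'=W(\overline k)[[x_2,\dots,x_d]]$.

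\begin{proposition}\label{prop:residue}
The map $H^d_\m(A^+)\to H^d_\m(A'^+)$ is injective.
\end{proposition}

When $[k:k^p]$ is infinite, Artin approximation does not apply directly, and we need two lemmas. Let $\Lambda$ consist of the $x_i$ and the chosen lifts. Let $\partial_\lambda$, for $\lambda\in\Lambda$, be the dual derivations of $\overline A=A/p$.

\begin{lemma}\label{lem:derivation}
Given $a_1,\dots,a_s\in A$, there is a finitely generated subring $A_0$ containing them with the following property. Every derivation from $A_0$ to an $\overline A$-module $N$ agrees on the $a_i$ with a finite sum $\sum n_\lambda\partial_\lambda$, where $n_\lambda\in N$.
\end{lemma}

\begin{proof}
We first show that $(\partial_\lambda):Q\otimes\Omega_{\overline A}\to\prod_\Lambda Q$ is injective for every finite $\overline A$-module $Q$. By Popescu's theorem $\Omega_{\overline A}$ is flat, so we may take $Q=\overline A/\p$ with $\p$ prime. It suffices to show that $(\partial_\lambda y_i)$ has rank $r$ modulo $\p$ whenever $dy_1,\dots,dy_r$ are independent in $\kappa(\p)\otimes\Omega_{\overline A}$.

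Let $\mathfrak P$ be the prime of $\overline A[z_1,\dots,z_r]$ over $\p$ that contains the elements $z_i^p-y_i$. They are independent in the cotangent space at $\mathfrak P$, since their differentials are independent. Complete at the maximal ideal containing $\mathfrak P$; this changes neither the quotient $D$ by $\mathfrak P$ nor that cotangent space. By Nagata's Jacobian criterion \cite[Theorem 30.10]{Mat}, derivations of a power series ring over a field separate the cotangent space at each prime. So there are derivations $\overline A\to D$ whose matrix on the $y_i$ has rank $r$. Modulo any power of $\m$, each of them agrees on the $y_i$ with a finite combination of the $\partial_\lambda$. Krull's intersection theorem now gives the claim.

Let $Q$ be the quotient of $\overline A^s$ by the vectors $(\partial_\lambda a_i)_i$, with generators $e_i$. By the above, $\sum e_i\otimes da_i=0$ in $Q\otimes\Omega_{\overline A}$. This relation already holds in $Q\otimes\Omega_{A_0}$ for some $A_0$. For a derivation $\partial:A_0\to N$, it gives $\sum e_i\otimes\partial a_i=0$ in $Q\otimes N$, which is the assertion.
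\end{proof}

The map $\bZ[\Lambda]\to A$ is $\m$-adically formally \'etale. So shifting finitely many $\lambda$ to $\lambda+\epsilon_\lambda$ defines a Taylor map $A\to A[[\epsilon]]$. Given a ring map $\psi:A\to D$ and nilpotent values $\epsilon_\lambda\in D$, we obtain a new ring map $\psi^\epsilon:A\to D$.

\begin{lemma}\label{lem:taylor}
Let $\psi,\psi':A\to D$ agree modulo a nilpotent ideal $I$ containing $p$. On any finite subset of $A$, we have $\psi'=\psi^\epsilon$ for suitable $\epsilon_\lambda\in I$.
\end{lemma}

\begin{proof}
We prove this modulo $I^j$, for all finite subsets, by induction on $j$. Given the subset, choose $A_0$ by Lemma \ref{lem:derivation}, and arrange that $\psi'\equiv\psi^\epsilon$ modulo $I^j$ on $A_0$. The difference is a derivation $A_0\to I^j/I^{j+1}$. On the subset it equals some $\sum n_\lambda\partial_\lambda$. Replace $\epsilon_\lambda$ by $\epsilon_\lambda+n_\lambda$.
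\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:residue}]
We claim that a finitely generated $A$-algebra $T$ that maps to $A'$ also maps to $A^+$.

This suffices. Let $R\subseteq A^+$ be finite over $A$, and suppose that a class in $H^d_\m(R)$ dies in $A'^+$. Then it dies in a subring $T'\supseteq R$ that is finite over some finitely generated $T\subseteq A'$. A map $T\to A^+$ extends to $T'$. Its restriction to $R$ is conjugate to the inclusion, so the class dies in $A^+$.

To prove the claim, note that $A[1/p]\to A'[1/p]$ is regular, by the Jacobian criterion with the derivations $\partial/\partial x_i$. By Popescu's theorem we may assume that $T[1/p]$ is smooth over $A$. The ring $A^+$ is $p$-henselian and $p$-torsion free. By Elkik's theorem \cite[Proposition 5.4.13]{GR}, there is a $j$ such that it suffices to map $T$ to $A^+/p^j$.

For $q$ a power of $p$, let $V_q\subseteq W(\overline k)$ be the Cohen ring of $k^{1/q}$ that contains the Teichm\"uller $q$-th roots of the chosen lifts. The ring $\bigcup_qk^{1/q}[[x]]$ is Noetherian and $F$-finite \cite[Section 6]{HH}, hence excellent, and its residue field is perfect. So $\bigcup_qV_q[[x]]/p^j\to A'/p^j$ is regular. Apply Popescu's theorem and Hensel's lemma. After a finite unramified extension of $V$, we get a map $T\to A_q/p^j$ for some $q$, where $A_q=V_q[[x^{1/q}]]$.

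The inverse of the $q$-th power map gives an $A$-algebra map $A_q\to\overline A^{1/q}\to A^+/p^{1/q}$. Since $A_q$ is a filtered colimit of smooth $\bZ_{(p)}$-algebras, this lifts to a ring map $\psi:A_q\to D$, where $D$ is an ultrapower of $A^+/p^j$. By Lemma \ref{lem:taylor}, some $(\psi|_A)^\epsilon$ agrees with the structure map $A\to D$ on the coefficients of a presentation of $T$.

Monic polynomials have roots in $D$, so we can solve $(\psi(\lambda^{1/q})+\epsilon'_\lambda)^q=\psi(\lambda)+\epsilon_\lambda$. The $\epsilon'_\lambda$ are nilpotent, and the Taylor shift $\psi^{\epsilon'}:A_q\to D$ extends $(\psi|_A)^\epsilon$. It carries the solution of the equations of $T$ in $A_q/p^j$ to a solution in the $A$-algebra $D$. By \L o\'s's theorem there is a solution in $A^+/p^j$.
\end{proof}

\section{Thresholds in complete local rings}\label{sec:local}

\subsection{Vanishing of almost zero classes}
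We first show that thresholds are attained. The outline is that of \cite{Smi}: induction on the dimension gives a Frobenius-stable module of finite length, and such a module vanishes in $R^+$.

\begin{lemma}\label{lem:localize}
Let $(R,\m)$ be a complete normal local domain of dimension $d$, and let $\p$ be a prime of height $c$ containing $p$. Assume that almost zero classes in $H^c_\p((\widehat{R_\p})^+)$ vanish. Let $C$ be an $\m$-adically complete perfectoid BCM $R$-algebra, and let $\tau_C\subseteq\omega_R$ be dual to the image of $H^d_\m(R)\to H^d_\m(C)$. Then $\widehat\tau_\p\subseteq\tau_C\widehat{R_\p}$.
\end{lemma}

\begin{proof}
Choose a complete regular subring $A$ over which $R$ is finite. Then $C$ is $A$-flat, and the structure map is an element $\xi\in\Hom_A(R,C)=\omega_R\otimes_AC$. For an injective $A$-module $I$, we have $R\otimes I=\Hom_A(\omega_R,I)$, and the map $R\otimes I\to C\otimes I$ is evaluation at $\xi$.

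Take $I=H^d_\m(A)$. Every map $\omega_R/\tau_C\to I$ kills $\xi$. The module $(\omega_R/\tau_C)\otimes_AC$ is $\m$-adically separated, since $C$ is flat and complete. Hence $\xi\in\tau_C\otimes_AC$.

Now take $I$ to be the injective hull of $A/(\p\cap A)$, so that $H^c_\p(R_\p)$ is a summand of $R\otimes I$. A class $\theta\in H^c_\p(R_\p)$ that annihilates $\tau_C$ then dies in $H^c_\p(C_\p)$.

The $\p$-adic completion of $C_\p$ is perfectoid \cite[Proposition 2.1.11]{CS}. Since $H^d_\m(C)\neq0$, there is a nonzero $R$-linear map $C\to\omega_R$, and so $\p C_\p\neq C_\p$. By flatness over $A$, this completion is a BCM $\widehat{R_\p}$-algebra. Theorem \ref{thm:bcm} and the hypothesis show that $\theta$ annihilates $\widehat\tau_\p$. Matlis duality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:naz}
Let $(R,\m)$ be a complete local domain of dimension $d$ and residue characteristic $p$. Then every almost zero class in $H^d_\m(R^+)$ is zero.
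\end{proposition}

\begin{proof}
In characteristic $p$ this is \cite{Smi}. For $d=1$ it is clear, as $R^+$ is a valuation ring of rank one. Let $R$ have mixed characteristic with $d\geq2$, and argue by induction on $d$. By Proposition \ref{prop:residue}, after enlarging $R$ we may work in Setting \ref{set:main} with $f=p$. We may also assume that the class is $g$-almost zero and comes from $H^d_\m(R)$.

By Proposition \ref{prop:main}(c), its image in $H(0)$ lies in the module $Z_0$ of $g$-almost zero elements of $Z(0)$. By Proposition \ref{prop:main}(d), $\varphi$ is an injective $p$-linear endomorphism of $Z_0$.

We claim that $Z_0$ has finite length. Take a normal $S$ as in Proposition \ref{prop:main}(b), and an $S^+$-algebra $C$ as in Theorem \ref{thm:bcm}. The almost zero classes in $H^d_\m(A^+)$ that come from $S$ form the Matlis dual of $\bB^0(\Spec S,0)/\tau_C$. By Lemma \ref{lem:localize} and induction, the support of this quotient meets $V(p)$ only in the closed point. So the $p$-torsion of its dual has finite length, which proves the claim.

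If $Z_0\neq0$, it contains a nonzero $\varphi$-fixed vector, because $k$ is algebraically closed. Let $U$ and $U^\flat$ be the punctured spectra of $A^+$ and of its tilt. The identification $A^+/p=A^{+\flat}/p^\flat$ embeds $H^d_\m(A^+)[p]$ in $H^{d-1}(U^\flat,\cO)$, and it carries $\varphi$ to Frobenius. By the Artin--Schreier sequence, fixed vectors come from $H^{d-1}_{\text{\'et}}(U^\flat,\mathbf F_p)$.

This group equals $H^{d-1}_{\text{\'et}}(U,\mathbf F_p)$, since tilting preserves the torsion \'etale cohomology of open sets containing the generic fibre \cite[Theorem 2.2.7]{CS}. The latter vanishes because $U$ is normal with algebraically closed function field \cite[Proposition 3.10]{Bha}. Hence $Z_0=0$.
\end{proof}

\subsection{Discreteness and rationality}
We now adapt the argument of \cite{KLZ}. Recall the Hartshorne--Speiser--Lyubeznik theorem \cite[Proposition 1.11]{HS}, \cite[Proposition 4.4]{Lyu}: a locally nilpotent $p$-linear endomorphism of an Artinian module over a Noetherian local $\mathbf F_p$-algebra is nilpotent.

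\begin{proof}[Proof of Theorem B]
The case $d=1$ is clear. In mixed characteristic, Proposition \ref{prop:residue} reduces us to Setting \ref{set:main}, and we take $n$ and $Z(t)$ from Proposition \ref{prop:main}. In characteristic $p$, take $B=R^+$ and $n=1$, let $Z(t)$ be the image of $H^d_\m(f^{-t}R)$, and let $\varphi$ be Frobenius. The argument below applies to both cases.

For $\eta\in H(t)$, let $\nu(\eta)$ be the infimum of the $s\geq t$ such that $\eta$ dies in $H(s)$. For $s\in\bR$, let $\ell(s)$ be the largest element of $\frac1n\bZ$ that is strictly less than $s$. Put
\[
\cT=\tfrac1n\bZ\cup\{\nu(\eta)\mid\eta\in Z(t),\ t\in\tfrac1n\bZ\}.
\]
This set is stable under integer translation. By Proposition \ref{prop:main}(c), it contains $\nu(\eta)$ for every $\eta\in H(0)$ that comes from $H^d_\m(R)$.

Each $s\in\cT\setminus\frac1n\bZ$ is $\nu(\eta)$ for a short class $\eta\in Z(\ell(s))$. Since $\varphi$ is injective and commutes with the transition maps, $ps=\nu(\varphi(\eta))$. Thus $p\cT\subseteq\cT$.

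The submodules $\{\eta\in Z(t)\mid\nu(\eta)\leq s\}$ satisfy the descending chain condition. So $\cT$ contains no bounded strictly decreasing sequence. Every point of its closure is therefore isolated from the right, and the closure is countable.

Suppose that $\cT/\bZ$ is infinite. Its accumulation points form a nonempty countable compact subset of $\bR/\bZ$, stable under multiplication by $p$. Choose a minimal nonempty closed stable subset of it. By Baire's theorem this subset has an isolated point, and by minimality that point is periodic. We obtain $s\in\bR$ and $r\geq1$ such that $p^rs\equiv s$ modulo $\bZ$, and such that $s$ is the limit of a strictly increasing sequence in $\cT$.

For $u\in\bR$, put $N(u)=\{\eta\in Z(\ell(u))\mid\nu(\eta)<u\}$. Its elements are short. So $\varphi$, followed by the transition from $p\ell(u)$ to $\ell(pu)$, defines a map $\Phi:N(u)\to N(pu)$. By induction on $e$,
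\[
\Phi^e(\eta)=0\quad\Longleftrightarrow\quad\eta\text{ dies in }H\big(\ell(p^eu)/p^e\big).
\]
As $e$ grows, $\ell(p^eu)/p^e$ tends to $u$. Hence every element of $N(u)$ is killed by an iterate of $\Phi$.

Identify $N(p^rs)$ with $N(s)$ by a power of $f$. Then $\Phi$ is a locally nilpotent $p$-linear endomorphism of the Artinian module $\bigoplus_{i<r}N(p^is)$. So $\Phi^e=0$ for some $e$. It follows that $\cT$ misses the nonempty interval $(\ell(p^es)/p^e,s)$, contrary to the choice of $s$.

Thus $\cT/\bZ$ is finite. Being stable under multiplication by $p$, it consists of rational numbers. Finally, for $\eta\in H^d_\m(R)$, the class $f^{\nu(\eta)}\eta\in H^d_\m(R^+)$ is $f$-almost zero. It vanishes by Proposition \ref{prop:naz}.
\end{proof}

\section{Test modules of pairs}\label{sec:pairs}

\subsection{Regular base change}

\begin{proposition}\label{prop:regular}
Let $X'\to X$ be a regular morphism of normal integral excellent schemes with compatible dualizing complexes, and let $x'\mapsto x$. Then
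\[
\widehat\tau_{x'}=\widehat\tau_x\widehat{\cO}_{X',x'}=\bigcap_{Y\to X}\tau_Y\widehat{\cO}_{X',x'}.
\]
\end{proposition}

\begin{proof}
In residue characteristic zero, a resolution pulls back to a resolution. So assume residue characteristic $p$. The map $R\to R'$ of completed local rings is regular \cite{And}. The second equality follows from Chevalley's lemma. Pulling back alterations shows that $\widehat\tau_{x'}$ lies in the last term. It remains to show that each $w\in\widehat\tau_x$ is a trace from every finite extension $S'$ of $R'$.

Apply Lemma \ref{lem:lift} inductively to a coordinate hyperplane $E\subseteq\bP^r_R$, with $-F$ the sum of the other coordinate hyperplanes. We find that $w\,d\log t_1\wedge\dots\wedge d\log t_r$ lies in $\bB^0(\bP^r_R,F-E)$. Hence $w\,dt_1\wedge\dots\wedge dt_r$ is a trace from every finite cover of $\mathbf A^r_R$.

By Popescu's theorem, $S'=S_1\otimes_{R_1}R'$, where $R_1$ is an \'etale $R[t_1,\dots,t_r]$-domain and $S_1$ is finite over $R_1$ with full support. Let $P$ be the normalization of $R[t]$ in a large finite normal field extension. Then $S_1$ maps to the normal ring $P\otimes_{R[t]}R_1$. So there is an $R_1$-linear map $S_1\to\omega_R\otimes_RR_1$ sending $1$ to $w$. Base change it to $R'$.
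\end{proof}

\subsection{Inverting $p$}
We deduce the next statement from the case of a DVR base, by restricting to exceptional divisors.

\begin{proposition}\label{prop:generic}
Let $R$ be a complete normal local domain of mixed characteristic, and let $\tau=\bB^0(\Spec R,0)$. Then $\tau[1/p]$ is the multiplier module $\mathcal J(\omega_{R[1/p]})$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $Z$ be normal, integral, projective and flat over a complete DVR of mixed characteristic, with smooth generic fibre. Let $L$ be an ample $\bQ$-Cartier divisor that is Cartier on the generic fibre. We claim that
\[
\bB^0(Z,-L)[1/p]=H^0(Z[1/p],\omega(L)).
\]
This is clear if $\dim Z=1$. Otherwise, let $S=\bigoplus_{j\geq0}H^0(Z,\lfloor jL\rfloor)$. By \cite[Theorem 6.10, Corollary 6.12]{BMP24}, there is a submodule $\tau^a_{\rm alt}(\omega_S)$ that lies in all trace images and satisfies
\[
\tau^a_{\rm alt}(\omega_S)[1/p]=\mathcal J(\omega_{S[1/p]})=\bigoplus_{j>0}H^0(Z[1/p],\omega(jL)).
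\]
Apply this to the section rings of the finite covers of $Z$, and take degree one.

\emph{Step 2.} We may assume $\dim R\geq2$. Let $\p$ be a maximal ideal of $R[1/p]$. Choose a log resolution of $R_\p$ with $\p\cO=\cO(-G)$. Choose it with an effective $\bQ$-divisor $F_0$ such that $-F_0$ is ample, $\lfloor F_0\rfloor=0$, and $F_0+G$ has simple normal crossing support. Put
\[
F_s=F_0+sG,\qquad T_s=H^0(\omega(-\lfloor F_s\rfloor)).
\]
Then $T_0=\mathcal J(\omega_{R_\p})$ contains $\tau_\p$, and $T_{s_1}\subseteq\p T_0$ for a large integer $s_1$. After perturbing $F_0$, the divisor $\lfloor F_s\rfloor$ jumps by one component of $G$ at a time for $s\leq s_1$. By Nakayama's lemma, it suffices to prove $T_{s-\epsilon}\subseteq\tau_\p+T_s$ at each jump $s$.

Let $F=F_s$, and let $E$ be the component that jumps. Extend a sufficiently divisible ideal $H^0(\cO(-jF))$ to $R$, and let $Y$ be its normalized blowup. Then $Y$ extends the resolution, and $F$ extends to an effective $\bQ$-Cartier divisor with $-F$ ample. The closure of $E$ is projective over the one-dimensional ring $R/\p$. The coefficient of $E$ in $F$ is a positive integer, so we can restrict $F$ to $E$ after subtracting a principal divisor.

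By Kawamata's covering theorem \cite[Theorem 17]{Kaw}, some finite cover $Z\to E$ satisfies Step 1 with $L=-F$. Finite trace maps split in characteristic zero. Hence $\bB^0(E^\nu,F)[1/p]$ is all of $H^0(E[1/p],\omega_E(-\lfloor F\rfloor))$. This space contains $T_{s-\epsilon}/T_s$ through the residue map.

By Lemma \ref{lem:lift}, each of its elements is the residue of an element of $\bB^0(Y,F-E)_\p$. Since $F-E\geq0$, this last module lies in $\tau_\p\cap T_{s-\epsilon}$.
\end{proof}

\subsection{Stabilization}

\begin{theorem}\label{thm:pairs}
Let $X$ be as in Theorem A, and let $F$ be a $\bQ$-Cartier $\bQ$-divisor.
\begin{enumerate}
\item[(a)] The sheaves $\Tr\pi_*\cO_Y(\lceil K_Y-F\rceil)$ stabilize. The stable value $\tau(\omega_X,F)$ commutes with regular base change.
\item[(b)] For each effective Cartier divisor $G$, there is an $n$ such that $\tau(\omega_X,F+tG)$ depends only on $\lfloor nt\rfloor$, for rational $t\geq0$.
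\end{enumerate}
\end{theorem}

\begin{proof}
If the base contains $\bQ$, use a log resolution. Otherwise, work locally and pass to a finite cover. We may then assume that $X=\Spec R$, $F=0$ and $G=\Div f$. Once stabilization is known, base change follows from Proposition \ref{prop:regular}.

Suppose first that $R$ is complete local of residue characteristic $p$, and put $\tau=\bB^0(X,0)$. It lies in every $\tau_Y$, and we claim that $\tau\widehat{R_\p}=\widehat\tau_\p$ for all $\p$. For $p\notin\p$ this is Proposition \ref{prop:generic}. For $p\in\p$, use Proposition \ref{prop:naz} and Lemma \ref{lem:localize}, with $C$ the $\m$-adic completion of $R^+$. Lemma \ref{lem:stab} gives (a), and (b) is the Matlis dual of Theorem B.

In general, write $R=D[a_1,\dots,a_r]$, where $D$ is the image of the local base. Let $S$ be the normalization of the graded ring $D[z,a_1z,\dots,a_rz]$, so that $S[1/z]=R[z^{\pm1}]$. Let $\widehat S$ be the product of the completions of $S$ at its finitely many homogeneous maximal ideals. Every homogeneous prime lies in one of these, so $\Spec\widehat S[1/z]\to X$ is regular and surjective.

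By the complete case, Proposition \ref{prop:regular} and Lemma \ref{lem:stab}, the pullbacks of the $\tau_Y$ to $\widehat S[1/z]$ stabilize. Faithful flatness gives (a). For (b), apply the complete case to $z^jf\in S$ with $j\gg0$.
\end{proof}

\begin{corollary}\label{cor:adjoint}
Let $X$ be as in Theorem A. Let $D$ be a prime divisor with $K_X+D+\Delta$ $\bQ$-Cartier, and choose compatible prime divisors $D_Y$ over $D$ on the alterations $Y$. Then the sheaves
\[
\Tr\pi_*\cO_Y\big(K_Y+D_Y-\pi^*(K_X+D+\Delta)\big)
\]
stabilize.
\end{corollary}

\begin{proof}
Locally, $K_X+D+\Delta$ becomes principal on a finite cover. So it suffices to show that the system $\{\pi_*\omega_Y(D_Y)\}$ is Mittag-Leffler. Normalize $\omega_Y^\bullet$ to have $\omega_Y$ in degree zero. There are exact sequences
\[
0\to\pi_*\omega_Y\to\pi_*\omega_Y(D_Y)\to\pi_*\omega_{D_Y}\to R^1\pi_*\omega_Y^\bullet.
\]
The $D_Y$ are cofinal among the alterations of $D$. So the first and third systems are Mittag-Leffler, by Theorem \ref{thm:pairs}(a) applied to Stein factorizations. It remains to show that the last system is pro-zero.

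Given $Y$, choose $Y'$ so that the image of the transition map has minimal support. At a generic point $x$ of that support, the image has finite length. Its Matlis dual is a submodule of $H^{c-1}_x(Y',\cO)$, where $c=\dim\cO_{X,x}$. It dies on a further alteration. This follows from Theorem \ref{thm:bhatt}(a) in residue characteristic $p$, and from Grauert--Riemenschneider vanishing \cite{Mur} in residue characteristic zero. By minimality, the support is empty.
\end{proof}

\section{Test ideals of non-principal ideals}\label{sec:ideals}

We pass to a principal ideal through the extended Rees algebra. In equal characteristic this device appears in \cite{BuMS,AS}.

Let $X=\Spec R$ be as in Theorem A, and assume for now that $K_X+\Delta=0$. Thus $\tau_Y(t)=\Tr H^0(Y,\cO(\lceil K_Y-tM\rceil))$. Let $X_1\to X$ be the normalized blowup of $\fa$, and let $T$ be the normalization of $R[u,\fa u^{-1}]$. Then $\omega_T\subseteq\omega_R[u^{\pm1}]\,d\log u$. Let $\ct:\omega_T\to\omega_R$ take the coefficient of $u^0\,d\log u$.

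Let $Y\to X_1$ be an alteration on which $M/n$ is Cartier. Put
\[
T_{Y,n}=\Spec_Y\bigoplus_{s\in\frac1n\bZ}\cO_Y(\min(s,0)M)\,u^s.
\]
This is an alteration of $\Spec T$. Locally on $Y$ it is the nodal curve $u^{1/n}v^{1/n}=a^{1/n}$, where $a$ is an equation of $M$. So it is normal, and its canonical sheaf is the pullback of $\omega_Y$ times $d\log u^{1/n}$.

The trace sends $wu^s\,d\log u^{1/n}$ to $\Tr(w)u^s\,d\log u$ if $s\in\bZ$, and to zero otherwise. Hence, for $0\leq t\in\frac1n\bZ$, the module $N_Y(t):=\Tr\big(u^tH^0(\omega_{T_{Y,n}})\big)$ is graded, and
\begin{equation}\label{eq:ct}
\ct(N_Y(t))=\tau_Y(t).
\end{equation}

\begin{proposition}\label{prop:rees}
For each rational $t\geq0$, the modules $\tau_Y(t)$ stabilize. Their stable value is $\sigma(t):=\ct\big(\tau(\omega_T,t\Div u)\big)$.
\end{proposition}

\begin{proof}
By \eqref{eq:ct}, $\sigma(t)$ lies in every $\tau_Y(t)$. We check the hypothesis of Lemma \ref{lem:stab} at a point $x\in X$.

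If $x$ has residue characteristic zero, take $Y$ regular over $x$ with $M$ of simple normal crossing support. Then $T_{Y,n}$ is toroidal over $x$, so it has rational singularities there. By \eqref{eq:ct}, $\sigma(t)=\tau_Y(t)$ at $x$.

If $x$ has residue characteristic $p$, we may replace $R$ by $\widehat{\cO}_{X,x}$, by Theorems \ref{thm:bhatt}(d) and \ref{thm:pairs}(a). We must show that every $w\in\bB^0(X_1,tM)$ lies in $\sigma(t)$.

Let $P$ be the blowup of $\bP^1_{X_1}$ along the ideal $(u,\fa)$, with exceptional divisor $V$. Let $E_0$ and $E_\infty$ be the strict transforms of $u=0$ and $u=\infty$. Then $P$ is normal, $E_0\cong X_1$, and $V|_{E_0}=M$. The divisor $E_\infty-V$ is globally generated. So for an integer $c>t$, the negative of $F=tV-cE_\infty$ is big and semiample.

By Lemma \ref{lem:lift}, $w$ is the residue of some $\widetilde w\in\bB^0(P,F-E_0)$. The open set $P\setminus(E_0\cup E_\infty)$ is $T_{X_1,1}$, and on it $F-E_0=t\Div u$. By Theorem \ref{thm:bhatt}(d), $\widetilde w\in\tau(\omega_T,t\Div u)$. Finally, $\ct(\widetilde w)=w$.
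\end{proof}

\begin{proof}[Proof of Theorem A]
Alterations of the members of a finite affine cover are dominated by one alteration of $X$. So we may work locally, and pass to a finite cover on which $K_X+\Delta$ is principal. This reduces us to the situation above.

By Theorem \ref{thm:pairs}(b) for $T$, there is an $n$ such that $\sigma(t)$ depends only on $\lfloor nt\rfloor$. We first find one $Y$ with $\tau_Y(t)=\sigma(t)$ for all $0\leq t\in\frac1n\bZ$.

Choose $Y\to X_1$ with $M/n$ Cartier that computes the sheaves $\tau(\omega_{X_1},tM)$ for $t=0,\frac1n,\dots,\frac{n-1}n$. Fix such a $t$. Away from $V(\fa u^{-1})$, the scheme $\Spec T$ is a $\mathbf G_m$-bundle over $X_1$, and $\Div u$ is the pullback of $M$. By Theorem \ref{thm:pairs}(a), $N_Y(t)=\tau(\omega_T,t\Div u)$ on this open set. Hence, for some $e$,
\[
(\fa u^{-1})^eN_Y(t)\subseteq\tau(\omega_T,t\Div u).
\]
The module $N_Y(t)$ is finitely generated over $R[u,\fa u^{-1}]$. So for $j\gg0$, its $u^{-j}$-component lies in the left side. Multiplying by $u^j$ and using \eqref{eq:ct}, we get $\tau_Y(t+j)=\sigma(t+j)$ for all large integers $j$. Only finitely many exponents in $\frac1n\bZ$ remain. Proposition \ref{prop:rees} handles them after we enlarge $Y$.

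Now let $t\geq0$ be real. Put $t_0=\lfloor nt\rfloor/n$, and choose a rational $t_1\in[t,t_0+\frac1n)$. For every $Y'$ dominating $Y$,
\[
\sigma(t_1)\subseteq\tau_{Y'}(t)\subseteq\tau_Y(t_0)=\sigma(t_0)=\sigma(t_1).
\]
This proves the main assertion and (a). Part (c) follows from Proposition \ref{prop:rees} and Theorem \ref{thm:pairs}(a).

For (b), we may take $t$ rational and $G=\Div g$. Theorem \ref{thm:pairs}(b) gives $\tau(\omega_T,t\Div u)=\tau(\omega_T,t\Div u+\epsilon G)$ for small $\epsilon$. The computation behind \eqref{eq:ct} then shows that $\sigma(t)\subseteq\Tr H^0(Y',g^\epsilon\omega_{Y'}(-tM))$ for all large $Y'$. The reverse inclusion is clear.
\end{proof}

\section{Examples and further questions}

Let $(R,\m)$ be a complete regular local ring of residue characteristic $p$. By Matlis duality, $\tau(R,t\Div f)=R$ if and only if $f^t\notin\m R^+$.

A log resolution computes the multiplier ideals of all divisors with a given support. The first example shows that in general no alteration does this for test ideals. It is a mixed characteristic version of the non-polyhedral constancy regions found in characteristic $p$ by P\'erez \cite{Per}.

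\begin{example}\label{ex:two}
Let $p$ be odd and $R=\bZ_p[[x]]$. For $0<t<1$, put
\[
\Delta_t=(1-t)\Div(px)+t\Div(x+p).
\]
Since $p,x$ is a regular sequence on $R^+$, we have $\tau(R,\Delta_t)=R$ if and only if $(x+p)^t\notin(p^t,x^t)R^+$.

Let $q=p^e$, $y=x^{1/q}$ and $z=(x+p)^{1/q}-y$. By the binomial theorem, $z^q$ is $p$ times a unit. So $z$ is a unit times $p^{1/q}$. Now $y+z\in(y,z)$, whereas $(y+z)^2\notin(y^2,z^2)$. Hence
\[
\tau(R,\Delta_{1/q})\neq R\quad\text{and}\quad\tau(R,\Delta_{2/q})=R\qquad\text{for all }e\geq1.
\]
On a fixed alteration, $\lceil-\Delta_t\rceil$ is constant for $0<t\ll1$. So no alteration computes $\tau(R,(px)^s(x+p)^t)$ for all $s$ and $t$.
\end{example}

\begin{example}\label{ex:base}
In the field generated by the $\zeta_{p^2}$ for all primes $p$, choose one extension of each $p$-adic valuation. It is discrete, with ramification index $p(p-1)\geq p$. The intersection $D$ of these valuation rings is a one-dimensional Krull domain of characteristic zero. So it is an excellent Dedekind domain.

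Let $X=\Spec D[x,y]$ and $f=xy(x+y)$. For $p\equiv2\pmod3$, put $t_p=\frac{2p-1}{3p}<\frac23$, and let $(R,\m)$ be the completed local ring at the origin over $p$. Modulo $p^{1/p}$, the element $f^{t_p}$ is a form of degree $2p-1$ in $x^{1/p}$ and $y^{1/p}$. Therefore $f^{t_p}\in(x,y,p^{1/p})R^+\subseteq\m R^+$.

Suppose that one alteration gave the smallest trace image for every $t$. That image would be constant for $t$ slightly less than $\frac23$. It would vanish at infinitely many points of the zero section, hence at its generic point. This is impossible, since the log canonical threshold of $f$ in characteristic zero is $\frac23$.
\end{example}

Example \ref{ex:base} uses infinitely many residue characteristics. Our proof uses the local base to reduce to finitely many complete local rings, and it leaves the intermediate case open.

\begin{question}
Does Theorem A hold for every normal integral excellent Noetherian scheme with a dualizing complex and only finitely many residue characteristics?
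\end{question}

\end{document}
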